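\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\cone}{\mathcal{C}}

\title{Uniqueness of the Ricci flow from three-dimensional conical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider Ricci flows which smooth out isolated conical singularities in dimension three. We assume scale-invariant bounds on the curvature and on the size of the smoothed region, but no lower curvature bound on the flow or on the initial space. Using a spectral gap valid on every three-dimensional gradient expanding soliton, we show that every such flow out of a cone is self-similar.

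It follows that a flow out of a closed space with conical singularities is determined by its tangent flows.

Finally, when the links are spheres, with arbitrary metrics, we prove that the flow is unique.
\end{abstract}

\section{Introduction and statement of the results}

The Ricci flow can be started from many singular spaces, and one would like the resulting smoothing to be canonical. Isolated conical singularities are the basic test case. Gianniotis and Schulze \cite{GS} smoothed those modelled on nonnegatively curved cones, using the expanding solitons constructed and classified by Deruelle \cite{De}. Uniqueness of the flow was proved by Flower, Lee and Schulze \cite{FLS} under nonnegative sectional curvature, and in some cases under a lower bound on the complex sectional curvature. Chan, Lavoyer and Lee \cite{CLL} treat stability and uniqueness for weakly PIC1 expanders.

Without a curvature condition, uniqueness can fail. Angenent and Knopf \cite{AK} found cones of dimension at least five with several expanders. Deruelle, Ozuch and Schulze \cite{DOS} showed that a linearly unstable expander gives rise to flows out of its cone which are not self-similar. They note that three-dimensional expanders of positive scalar curvature are stable. We settle the question in dimension three with no assumption on the sign of the curvature.

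We first describe the spaces and flows under consideration.

\begin{dfn}
Let $(\Sigma,\gamma)$ be a closed connected surface. The cone with link $(\Sigma,\gamma)$ is $\cone=(0,\infty)\times\Sigma$ with the metric $g_\cone=dr^2+r^2\gamma$.

A \emph{closed conical $3$-manifold} is a connected Riemannian manifold $(X,g_0)$ which is the union of a compact set and of finitely many disjoint open sets $(0,r_0)\times\Sigma_i$, on which
\[r^k|\nabla^k(g_0-dr^2-r^2\gamma_i)|\to0\quad\text{as }r\to0,\text{ for all }k\geq0.\]
We extend $r$ to a smooth positive function on $X$.
\end{dfn}

\begin{dfn}\label{def}
Let $(X,g_0)$ be a cone or a closed conical $3$-manifold. A \emph{flow out of $X$} is a complete connected Ricci flow $(M,g(t))_{t\in(0,T]}$, together with an open embedding $X\subset M$, such that for some constant $A$:
\begin{enumerate}
\item[(R1)] $g(t)\to g_0$ in $C^\infty_{\rm loc}(X)$ as $t\to0$;
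\item[(R2)] $|\Rm|\leq A/t$;
\item[(R3)] $M\setminus\{r>\sqrt t\}$ is a disjoint union of compact sets of $g(t)$-diameter at most $A\sqrt t$, one containing each region $(0,\sqrt t\,]\times\Sigma_i$.
\end{enumerate}
In the closed case $T$ is taken small. Two flows out of $X$ are \emph{isomorphic} if a diffeomorphism which is the identity on $X$ identifies them at all common times.
\end{dfn}

The topology of $M$ is not prescribed. Our basic estimate concerns solitons. We use the convention $\Rm(h)_{ij}=R_{ikjl}h_{kl}$, with $\Rm(g)=\Ric$.

\begin{thm}\label{gap}
Let $(M^3,g)$ be complete and connected, with $\Ric+\frac12g=\nabla^2f$. Every compactly supported symmetric $2$-tensor $h$ satisfies
\[Q(h):=\int_M\big(|\nabla h|^2-2\ps{\Rm(h)}{h}\big)e^f\;\geq\;\frac14\int_M|h|^2e^f.\]
\end{thm}

Strict stability was known under nonnegativity assumptions \cite{DL,CLL}. Our first application rules out the phenomenon of \cite{DOS} in dimension three.

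\begin{thm}\label{selfsim}
Every flow out of a three-dimensional cone is a gradient expanding soliton. More precisely, it extends to all $t>0$, and there is a function $f$ with $\Ric+\frac12g=\nabla^2f$ at time $1$, such that $\nabla f=\frac r2\partial_r$ on the cone and $g(t)=t\,\Phi_{-\log t}^*g(1)$, where $\Phi$ is the flow of $\nabla f$.
\end{thm}

A \emph{tangent flow} at a singular point is a limit of the flows $\lambda_j^{-2}g(\lambda_j^2t)$, $\lambda_j\to0$, based at that point (see Lemma \ref{comp}). It is a flow out of the corresponding cone, hence a soliton.

\begin{thm}\label{tangent}
Consider two flows out of the same closed conical $3$-manifold. If their tangent flows along some sequence $\lambda_j\to0$ are isomorphic at each singular point, then the two flows are isomorphic.
\end{thm}

We then assume that the links are spheres, so that the completion of $X$ is a topological manifold. The hypothesis on tangent flows can now be removed, which gives our main result.

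\begin{thm}\label{main}
Let $X$ be a cone or a closed conical $3$-manifold whose links are $2$-spheres, with arbitrary smooth metrics. Then any two flows out of $X$ are isomorphic. If $X$ is a cone, such a flow exists.
\end{thm}

\begin{rem}
All three applications concern the class of Definition \ref{def}. Some restriction is needed: convergence of distances alone does not determine the flow, even from the Euclidean plane \cite{TY}. We do not address existence in the closed case, nor the number of solitons over other links.
\end{rem}

\begin{rem}
The proof of Theorem \ref{gap} combines a weighted form of Koiso's formula \cite{Ko} with a Hardy inequality for the weight $R+\frac32$, where $R$ is the scalar curvature. Comparing linearized flows with the scalar curvature goes back to Anderson and Chow \cite{AC}, and functions of the form $c+tR$ serve as barriers in \cite{Ri}. The monotonicity in Section \ref{sec:self} is a local relative of the expander entropies of \cite{FIN,DS}. Weighted blow-up arguments for uniqueness appear in \cite{BK}, and deformation of the link in \cite{De,BC}.
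\end{rem}

Section \ref{sec:prel} collects preliminary estimates. Theorem \ref{gap} is proved in Section \ref{sec:gap}, and Theorems \ref{selfsim} and \ref{tangent} in Section \ref{sec:appl}. Section \ref{sec:sph} deals with spherical links.

\section{Preliminaries about flows out of conical singularities}\label{sec:prel}

We write the proofs for one singular point. With several, one passes to a subsequence in each blow-up argument so as to work near one of them. We set $r=0$ on $M\setminus X$, and
\[\rho=\sqrt{t+r^2},\qquad \Box=\partial_t-\Delta.\]
The Lichnerowicz Laplacian is $\Delta_Lh=\Delta h+2\Rm(h)-\Ric\circ h-h\circ\Ric$. We fix a smooth cutoff $\chi$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

Unless stated otherwise, constants depend only on $A$ and on bounds for $r^{2+k}|\nabla^k\Rm|$, $r^{k-1}|\nabla^kr|$ and $r/{\rm inj}$ for the metric $g_0$. They are therefore invariant under parabolic rescaling. Complete flows of bounded curvature are determined by any time slice at later times \cite{CZ}, so uniqueness only needs to be checked for small $t$.

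\begin{lem}\label{est}
A flow out of $X$ satisfies $|\nabla^k\Rm|\leq C_k\rho^{-2-k}$. On $\{r\geq\sqrt t\}$, the metrics $g(t)$ and $g_0$ are uniformly equivalent, and
\[|\nabla^k(g(t)-g_0)|\leq C_k\,t\,r^{-2-k}.\]
\end{lem}
\begin{proof}
We use \cite[Theorem 3.1]{Ch}. If a complete flow has $|\Rm|\leq A/t$ with $A\geq1$, and initially $|\Rm|\leq\ell^{-2}$ on $B(x,\ell)$, then $|\Rm|(x,t)\leq e^{CA}\ell^{-2}$. Apply this from a time $s$ with $\ell=c\,r(x)$, and let $s\to0$. We get $|\Rm|\leq Cr^{-2}$. The derivative bounds follow from Shi's estimates, in the form with initial derivative bounds \cite[Theorem 3.29]{MT} where $r\geq\sqrt t$. Integrating $\partial_tg=-2\Ric$ gives the rest.
\end{proof}

In particular $\{r\geq\sqrt t\}$ is closed in $M$, so $\chi(r/\sqrt t)$ is smooth on $M$.

\begin{lem}\label{comp}
Let $(M_j,g_j(t))_{t\in(0,1]}$ be flows out of $X_j$ with uniform constants. Suppose that the initial metrics converge to $g_\cone$ smoothly on compact subsets of a cone $\cone$. Then a subsequence converges to a flow out of $\cone$, through Cheeger--Gromov maps which are eventually the identity on each compact subset of $\cone$.

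If two such sequences $g_j,g_j'$ out of the same $X_j$ have isomorphic limits, there are diffeomorphisms $\phi_j:M_j\to M_j'$, equal to the identity on $\{r\geq1\}$, with $\sup|\phi_j^*g_j'(1)-g_j(1)|\to0$.
\end{lem}
\begin{proof}
Take base points at a fixed large value of $r$, where Lemma \ref{est} bounds the injectivity radius, and apply Hamilton's compactness theorem \cite{Ha1}. By Lemma \ref{est}, the inclusions of compact subsets of $\cone$ converge smoothly to an open embedding of $\cone$ in the limit, and (R1) holds there. After a correction tending to the identity, the Cheeger--Gromov maps respect these inclusions. The sets in (R3) stay within bounded distance of the base points. Hence they are covered by these maps, and (R3) passes to the limit.

For the last claim, compose the two Cheeger--Gromov maps on $\{r\leq1\}$ and extend by the identity. The difference of the metrics tends to zero on bounded sets, and is at most $Cr^{-2}$ elsewhere.
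\end{proof}

We compare flows in the DeTurck gauge. The metric $g+h$ solves the Ricci--DeTurck flow with background $g(t)$ when
\begin{equation}\label{dt}
\partial_th=\Delta_Lh+\big((g+h)^{ab}-g^{ab}\big)\nabla_a\nabla_bh+\nabla h*\nabla h+\Rm*h*h.
\end{equation}
The coefficients of the contractions are smooth functions of $h$. The following standard facts hold while $|h|\leq\eps_0$, for a small $\eps_0$; see \cite{Si} and \cite[Appendix A]{BK}.
\begin{enumerate}
\item[(D1)] With $\mathcal A=(g+h)^{-1}$, we have
\begin{equation}\label{sub}
(\partial_t-\mathcal A^{ab}\nabla_a\nabla_b)|h|^2\leq C\rho^{-2}|h|^2.
\end{equation}
\item[(D2)] For $\ell^2\leq t/2$, we have $\ell^k|\nabla^kh|(x,t)\leq C_k\sup|h|$, the supremum being over $B_t(x,\ell)\times[t-\ell^2,t]$.
\item[(D3)] Data $h(s)$ with bounded derivatives give a solution, which exists as long as $|h|<\eps_0$. The Ricci flow starting from $(g+h)(s)$ is $\Psi_t^*(g+h)(t)$, where $\Psi_t$ are diffeomorphisms with $\Psi_s={\rm id}$ and $|\partial_t\Psi_t|\leq C|\nabla h|\circ\Psi_t$.
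\end{enumerate}
Solutions of $\partial_th=\Delta_Lh$ satisfy (D2), and \eqref{sub} with $\mathcal A=g^{-1}$, with no smallness assumption.

\begin{lem}\label{bar}
Let $h$ be bounded and satisfy \eqref{sub} on $M\times[s,t_1]$, with $\frac12g^{-1}\leq\mathcal A\leq2g^{-1}$. For $a\in[0,\frac14]$, put
\[\delta=\sup_M\rho^a|h(s)|,\qquad K=\sup_{M\times[s,t_1]}\rho^a|h|.\]
If $\delta<\infty$, then
\[\text{\rm(i)}\ \ K\leq C(t_1/s)^C\delta,\qquad\text{\rm(ii)}\ \ \rho^a|h|\leq C\big(\delta+K\sqrt t/\rho\big).\]
\end{lem}
\begin{proof}
For large $N$, the function $(t/s)^N\big(t+\chi(r/\sqrt t)r^2\big)^{-a}$ is a supersolution of \eqref{sub}. This gives (i).

For (ii), consider $b=r^{-2a}(\delta^2+K^2L^2t/r^2)$ on $\{r\geq L\sqrt t\}$. It dominates $|h|^2$ on the parabolic boundary. Since $\delta\leq K$, we have
\[\partial_tb=K^2L^2r^{-2a-2},\qquad |\nabla^2b|+\rho^{-2}b\leq CK^2r^{-2a-2},\]
with $C$ independent of $L\geq1$. So $b$ is a supersolution for large $L$, and $|h|^2\leq b$. On $\{r\leq L\sqrt t\}$, (ii) is trivial.
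\end{proof}

\section{Proof of Theorem \ref{gap}}\label{sec:gap}

Put $S=\nabla^2f$, $w=\tr S=R+\frac32$ and $\Delta_f=\Delta+\nabla_{\nabla f}$. The soliton identity $\Delta_fR=-R-2|\Ric|^2$ becomes
\begin{equation}\label{w}
\Delta_fw=w-2|S|^2.
\end{equation}
On a complete expander $w\geq0$ \cite{Zh}. By the strong maximum principle, either $w>0$, or $w\equiv0$ and $S\equiv0$.

We write $\simeq$ for equality after integration against $e^f$. Set
\begin{gather*}
\tau=\tr h,\qquad D_{ijk}=\nabla_ih_{jk}+f_ih_{jk},\qquad B_{ijk}=D_{ijk}-D_{jik},\\
\xi=\dv h+h(\nabla f),\qquad \zeta=d\tau+\tau\,df.
\end{gather*}
Integrating the cross terms by parts gives
\begin{equation}\label{cross}
|\nabla h|^2\simeq|D|^2+w|h|^2,\qquad |\zeta|^2\simeq|d\tau|^2-w\tau^2.
\end{equation}
For $H=e^fh$ we have $\nabla H=e^fD$ and $\dv H-H(\nabla f)=e^f\dv h$. Integrate $\nabla_iH_{jk}\nabla_jH_{ik}\,e^{-f}$ by parts twice, commuting the derivatives in between. This yields
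\[D_{ijk}D_{jik}\simeq|\dv h|^2-\ps{\Ric+S}{h^2}+\ps{\Rm(h)}{h}.\]
In dimension three the Weyl tensor vanishes, so
\begin{align*}
\ps{\Rm(h)}h&=2\tau\ps{\Ric}h-2\ps{\Ric}{h^2}+\tfrac R2(|h|^2-\tau^2)\\
&=2\tau\ps Sh-2\ps S{h^2}+\left(\tfrac w2+\tfrac14\right)(|h|^2-\tau^2).
\end{align*}
Since $|D|^2=\frac12|B|^2+D_{ijk}D_{jik}$ and $\Ric+S=2S-\frac12g$, we obtain
\begin{equation}\label{Q1}
Q(h)=\int\Big(\tfrac12|B|^2+|\dv h|^2+\left(\tfrac w2+\tfrac14\right)(|h|^2+\tau^2)-2\tau\ps Sh\Big)e^f.
\end{equation}

The tensor $B$ is antisymmetric in its first two indices, and $\sum_jB_{ijj}=\zeta_i-\xi_i$. This sum has at most two nonzero terms, so $|B|^2\geq|\zeta-\xi|^2$. Next, expanding $\int\dv(e^f\tau\,h(\nabla f))=0$ gives
\[\ps{d\tau}{h(\nabla f)}+\tau\ps\xi{df}+\tau\ps Sh\simeq0.\]
Substituting $h(\nabla f)=\xi-\dv h$ and $\tau\,df=\zeta-d\tau$, this reads
\[\ps\xi\zeta\simeq\ps{d\tau}{\dv h}-\tau\ps Sh.\]
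Inserting these facts and \eqref{cross} in \eqref{Q1}, we get
\begin{align*}
Q(h)\geq\int\Big(&\tfrac12|\xi|^2+\left|\dv h-\tfrac12d\tau\right|^2+\tfrac14|d\tau|^2\\
&+\tfrac w2|h|^2-\tau\ps Sh+\tfrac14(|h|^2+\tau^2)\Big)e^f.
\end{align*}
If $w\equiv0$ the proof is complete. Otherwise, by \eqref{w},
\[|d\tau|^2\simeq w^2|d(\tau/w)|^2-\frac{\Delta_fw}w\tau^2\geq\Big(\frac{2|S|^2}w-1\Big)\tau^2.\]
Therefore
\[Q(h)\geq\int\Big(\frac{|wh-\tau S|^2}{2w}+\frac14|h|^2\Big)e^f.\tag*{\qed}\]

\section{First applications}\label{sec:appl}

\subsection{Flows out of cones are self-similar}\label{sec:self}

Let $g(t)$ be a flow out of a cone $\cone$. After rescaling, we assume $T=1$.

\begin{lem}\label{u}
There is a unique function $u$ with $\Box u=-\frac32$ and $|u-r^2/4|\leq Ct$. It is smooth up to $t=0$ on $\cone$. The quantities
\[E=\nabla^2u-t\Ric-\tfrac12g,\qquad q=|\nabla u|^2+t^2R-u,\qquad\sigma=2\tr E+q/t\]
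satisfy $|E|+|q|/t\leq Ct/\rho^2$, and
\begin{equation}\label{evol}
\partial_tE=\Delta_LE,\qquad|\Box q|\leq C|E|,\qquad\Box(t\sigma)=-2|E|^2.
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{est}, $u_0=\chi(r/\sqrt t)r^2/4$ has $|\Box u_0|\leq C$. Solve $\Box v_s=-\frac32-\Box u_0$ with $v_s(s)=0$. Then $|v_s|\leq Ct$, and we let $u=u_0+\lim_{s\to0}v_s$ along a subsequence. Uniqueness follows from the maximum principle.

Interior estimates give $|\nabla^ku|\leq C_kt^{1-k/2}$ where $r\leq2\sqrt t$. Where $r\geq2\sqrt t$, Schauder estimates up to $t=0$ at scale $r$ give $|\nabla^k\partial_tu|\leq C_kr^{-k}$. Hence $|\nabla^k(u-r^2/4)|\leq C_ktr^{-k}$ there. The Hessian of $r^2/4$ for $g_\cone$ is $\frac12g_\cone$, so $|E|\leq Ct/\rho^2$ and $|\nabla^kq|\leq C_kt\rho^{-k}$.

Along a Ricci flow, both $\nabla^2u$ and $t\Ric+\frac12g$ solve the Lichnerowicz heat equation, hence so does $E$. In particular $\Box\tr E=2\ps\Ric E$. From $\Box|\nabla u|^2=-2|\nabla^2u|^2$ and $\Box R=2|\Ric|^2$ we find
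\[\Box q=-2|E|^2-4\ps E{t\Ric+\tfrac12g}.\]
This proves \eqref{evol}. Finally $|\partial_tq|\leq Ct/\rho^2$, which integrates to the stated bound on $q$.
\end{proof}

By uniqueness, $u$ is compatible with rescalings and with the limits of Lemma \ref{comp}.

We call the flow an \emph{expander} if $E\equiv0$. In that case $q\equiv0$ by the maximum principle. The identities $\nabla q=0$ and $\Delta u=tR+\frac32$ then give
\[\partial_t\nabla u=\nabla\Delta u+2\Ric(\nabla u)=0.\]
So the vector field $\nabla u$ is independent of $t$, and equals $\frac r2\partial_r$ on $\cone$. It grows linearly, hence is complete, and $\mathcal L_{\nabla u}g=g-t\partial_tg$. Thus an expander has the form stated in Theorem \ref{selfsim}, and is isomorphic to its parabolic rescalings.

For a general flow out of $\cone$, put
\[f=u/t,\qquad m=t^{-3/2}e^f\,d{\rm vol}_{g(t)},\qquad\beta=f^{-1}e^{-f},\]
and let $\mathcal D=t\partial_t+\nabla_{\nabla u}$. Note that $|f-r^2/4t|\leq C$. Direct computation gives
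\begin{gather}
t\Box f=-f-\tfrac32,\qquad t|\nabla f|^2=f+q/t-tR,\label{f}\\
\mathcal Df=\tr E+q/t,\qquad t\partial_tm+\mathcal L_{\nabla u}m=\sigma m.\label{m}
\end{gather}

\begin{lem}\label{gauss}
For every large $F_0$ the following holds. If $v\geq0$ satisfies $v\leq Nf^{-1/2}$ on $\{f\geq F_0\}$, and $t\Box v\leq\frac14v+N\beta$ wherever $v>0$ in this set, then $v\leq C(F_0)N\beta$ on $\{f\geq F_0\}$.
\end{lem}
\begin{proof}
By \eqref{f} and Lemma \ref{u}, as $f\to\infty$,
\[t\Box\beta=\big(\tfrac12+O(f^{-1})\big)\beta,\qquad t\Box f^{-1/3}=\big(\tfrac13+O(f^{-1})\big)f^{-1/3}.\]
For $C=C(F_0)$ large and any $\eps>0$, the function $b=CN\beta+\eps f^{-1/3}$ satisfies $t\Box b\geq\frac3{10}b+N\beta$. It also dominates $v$ on $\{f=F_0\}$.

The ratio $y=v/b$ is bounded, and tends to $0$ uniformly as $f\to\infty$. Where $y\geq1$, it satisfies
\[t\Box y-2t\ps{\nabla\log b}{\nabla y}\leq-y/20.\]
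Hence $y\leq\max\big(1,(t_0/t)^{1/20}\sup y\big)$ for $t\geq t_0$. Let $t_0\to0$, then $\eps\to0$.
\end{proof}

Applying the lemma to $|E|$, and then to $|q|/t$, we get
\begin{equation}\label{decay}
|E|+|q|/t\leq C\beta\qquad\text{for large }f.
\end{equation}
Below, $\eta$ is a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and $\eta_F=\eta(f-F)$.

\begin{lem}\label{liou}
On an expander, let $\partial_th=\Delta_Lh$ for $t\in(0,1]$. If $|h|\leq C\rho^{-a-1}\sqrt t$ for some $a\in[0,\frac14]$, then $h=0$.
\end{lem}
\begin{proof}
We have $\Box|h|\leq C\rho^{-2}|h|$, so Lemma \ref{gauss} applies to $t^{a/2}|h|$. Consequently $I(t)=\int|h|^2m\leq Ct^{-a}$. By \eqref{m}, now with $E=0$ and $q=0$,
\[t\frac d{dt}\int\eta_F^2|h|^2m=2t\int\eta_F^2\ps{\Delta_fh+2\Rm(h)}h\,m.\]
Integrate by parts, and apply Theorem \ref{gap} to $\eta_Fh$ and the metric $g(t)/t$. The right side is then at most
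\[-\frac12\int\eta_F^2|h|^2m+2t\int|\nabla\eta_F|^2|h|^2m.\]
The last term tends to $0$ as $F\to\infty$, locally uniformly in $t$. So $t^{1/2}I(t)$ is nonincreasing. It tends to $0$ as $t\to0$, hence it vanishes.
\end{proof}

\begin{lem}\label{blow}
Let $g_j$ converge to an expander as in Lemma \ref{comp}. Let $h_j$ be bounded tensors on $M_j\times[s_j,1]$, which either solve $\partial_th=\Delta_Lh$, or solve \eqref{dt} with $\sup|h_j|\to0$. Fix $a\in[0,\frac14]$, and define $\delta_j,K_j$ as in Lemma \ref{bar}. If $\delta_j/K_j\to0$, then
\[K_j^{-1}\sup_{M_j}\rho^a|h_j(1)|\to0.\]
\end{lem}
\begin{proof}
By Lemma \ref{bar}(i), $s_j\to0$. By (D2), a subsequence of $h_j/K_j$ converges smoothly on compact sets to a solution of $\partial_th=\Delta_Lh$ on the expander. By Lemma \ref{bar}(ii), the limit satisfies the hypothesis of Lemma \ref{liou}, so it is zero. This proves the claim on bounded sets, and Lemma \ref{bar}(ii) controls the rest.
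\end{proof}

\begin{proof}[Proof of Theorem \ref{selfsim}]
Let $\theta(t)=\sup_M|E(t)|$, a continuous function of $t$. We first show that $\liminf_{t\to0}\theta(t)=0$.

The function $t\sigma$ is a bounded subsolution of the heat equation, and it tends to $0$ uniformly as $t\to0$. So $\sigma\leq0$. By \eqref{m}, the weighted volume $V_F(t)=\int\eta_F\,m$ satisfies
\[tV_F'=-\int\eta_F|\sigma|\,m+\int\eta'(f-F)\,(\tr E+q/t)\,m.\]
The shell $\{F\leq f\leq F+1\}$ has volume at most $CF^{1/2}t^{3/2}$. By \eqref{decay}, the last integral is therefore $O(F^{-1/2})$. Moreover $0\leq V_F\leq C(F)$, by (R2) and (R3). For fixed $F_1$ and all large $F$, we deduce
\[\int_{t_0}^1\int_{\{f\leq F_1\}}|\sigma|\,m\,\frac{dt}t\leq C(F)+CF^{-1/2}|\log t_0|.\]
Divide by $|\log t_0|$, let $t_0\to0$, and then let $F\to\infty$. The logarithmic time average of $\int_{\{f\leq F_1\}}|\sigma|m$ vanishes, for every $F_1$. So there are times $s_j\to0$ with
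\[\int_{s_j/2}^{s_j}\int_{\{f\leq j\}}|\sigma|\,m\,\frac{dt}t\to0.\]
Rescale so that $s_j$ becomes $1$, and pass to a limit. In the limit $\sigma=0$ for $t\in[\frac12,1]$, hence $E=0$ there by \eqref{evol}. Since $|E|\leq Ct/\rho^2$, we get $\theta(s_j)\to0$ along a subsequence.

Now suppose that $\theta(t_*)>0$ for some $t_*$, and put $K_j=\theta(s_j)^{1/2}+1/j$. For large $j$, there is a first time $t_j\in(s_j,t_*)$ with $\theta(t_j)=K_j$. As $\theta(s_j)/K_j\to0$, Lemma \ref{bar}(i) gives $s_j/t_j\to0$.

Rescale so that $t_j$ becomes $1$. Since $K_j\to0$, a subsequence of the rescaled flows converges to an expander. Lemma \ref{blow}, applied to $h_j=E$ with $a=0$, gives $\theta(t_j)/K_j\to0$. This is absurd, so $E\equiv0$.
\end{proof}

\subsection{Flows are determined by their tangent flows}

In this subsection $\mathcal F$ denotes one of the following:
\begin{itemize}
\item a single flow out of a closed conical manifold;
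\item the family of all expanders with a given constant $A$, whose links lie in a given compact set of smooth metrics.
\end{itemize}

\begin{prop}\label{stab}
There are $\eps,T_1,C>0$, depending only on $\mathcal F$, with the following property. Let $g\in\mathcal F$ and $0<s<T_1$. Let $h(s)$ have bounded derivatives and satisfy $|h(s)|\leq\eps$. Then the solution of \eqref{dt} exists on $[s,T_1]$, and
\begin{equation}\label{stabeq}
\sup_{M\times[s,T_1]}\rho^a|h|\leq C\sup_M\rho^a|h(s)|\qquad\text{for }a=0\text{ and }a=\tfrac14.
\end{equation}
For expanders one can take $T_1=1$.
\end{prop}
\begin{proof}
We claim that there are $\eps_1<\eps_0$, $T_1$ and $C$ such that \eqref{stabeq} holds on any interval $[s,t_1]\subset(0,T_1]$ on which $|h|\leq\eps_1$.

If not, there are solutions $h_j$ on intervals $[s_j,t_j]$ with
\[t_j\to0,\qquad\sup|h_j|\to0,\qquad\delta_j/K_j\to0.\]
Shortening the intervals, we may assume that $\sup\rho^a|h_j(t_j)|\geq K_j/2$. Rescale so that $t_j$ becomes $1$. A subsequence of the background flows converges to a flow out of a cone, which is an expander by Theorem \ref{selfsim}. This contradicts Lemma \ref{blow}.

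Take $\eps=\eps_1/2C$. By the case $a=0$, the bound $|h|\leq\eps_1$ improves to $|h|\leq\eps_1/2$, so the solution continues up to $T_1$ by (D3). For expanders, $T_1$ is arbitrary by scale invariance.
\end{proof}

\begin{prop}\label{crit}
Let $g\in\mathcal F$ be a flow out of $X$, and let $(M',g')$ be another flow out of $X$. Suppose that for arbitrarily small $s$ there is a diffeomorphism $\phi_s:M\to M'$, equal to the identity on $\{r\geq\sqrt s\}$, with $|\phi_s^*g'(s)-g(s)|\leq\eps$. Then $g$ and $g'$ are isomorphic.
\end{prop}
\begin{proof}
We may assume that $g'$ is defined up to $T_1$. Constants may now depend on $g'$, but not on $s$.

Solve \eqref{dt} with $h(s)=\phi_s^*g'(s)-g(s)$. By Lemma \ref{est}, $|h(s)|\leq Cs/r^2$ for $r\geq\sqrt s$. Hence $\sup\rho^{1/4}|h(s)|\leq Cs^{1/8}$. Proposition \ref{stab} and (D2) give
\begin{equation}\label{small}
|\nabla^kh|\leq C_k\,s^{1/8}\rho^{-1/4}(t-s)^{-k/2}.
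\end{equation}
By (D3), the map $\Theta_t^s=\Psi_t\circ\phi_s^{-1}$ is an isometry from $(M',g'(t))$ to $(M,(g+h)(t))$, and its speed is at most $C|\nabla h|$.

Let $s\to0$. By \eqref{small}, $\Theta^s_t$ tends to the identity on compact subsets of $X$, and $h\to0$ smoothly for $t>0$. So a subsequence of $\Theta_t^s$ converges to a map $\Theta$ which is independent of $t>0$. It is the identity on $X$, and is an isometry from $g'(t)$ to $g(t)$ for every $t\leq T_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tangent}]
The second part of Lemma \ref{comp}, applied to the rescaled flows, provides the maps $\phi_s$ of Proposition \ref{crit} for $s=\lambda_j^2$ and $j$ large.
\end{proof}

\section{Stronger results when the links are spheres}\label{sec:sph}

We show that a cone over $S^2$ carries exactly one expander, by deforming its link to the round sphere. The main step is a compactness statement, which rests on the following lemma.

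\begin{lem}\label{harm}
Let $(N^3,g)$ satisfy $\Ric+\frac12g=\nabla^2f$ and $R\geq-\frac32$. A harmonic map $\varphi:\mathbb C\to N$ of finite energy, along which $f$ is bounded above, is constant. In particular $N$ contains no nonconstant harmonic sphere.
\end{lem}
\begin{proof}
The Hopf differential is holomorphic and integrable, so it vanishes. If $\varphi$ is nonconstant, it is thus a branched minimal immersion. Let $e^{2\mu}|dz|^2$ be the induced metric, $\kappa$ its Gauss curvature and $\Delta'$ its Laplacian. Let $\bar\kappa\geq\kappa$ be the ambient curvature of the tangent plane. Away from branch points, $\Delta'\mu=-\kappa$, while
\[\Delta'(f\circ\varphi)=1+\tfrac R2+\bar\kappa\geq\tfrac14+\kappa.\]
So $e^{2(\mu+f\circ\varphi)}$ is subharmonic on $\mathbb C$. It is nonnegative and integrable, hence zero by the mean value inequality. This is a contradiction.
\end{proof}

\begin{prop}\label{proper}
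Let $\Gamma$ be a compact set of smooth metrics on $S^2$. All expanders with link in $\Gamma$ satisfy (R2) and (R3) with a common constant $A$.
\end{prop}
\begin{proof}
In this proof, constants depend only on $\Gamma$.

\emph{Step 1: the curvature bound.} We use pseudolocality in the following form \cite[Theorem 10.3]{Pe}, \cite{Lu}. Suppose that a complete flow of bounded curvature initially has $|\Rm|\leq\ell^{-2}$ on $B(x,\ell)$, and that this ball has volume at least $v\ell^3$. Then $|\Rm|(x,t)\leq(c\ell)^{-2}$ for $t\leq(c\ell)^2$, where $c=c(v)$.

Applied from times $s\to0$, this gives the estimates of Lemma \ref{est} on $\{r\geq L\sqrt t\}$, with uniform constants and a uniform $L$. We work at $t=1$ from now on. Enlarge $L$ so that $r^2$ is convex on $\{r\geq L\}$, and let $\Omega=\{r\leq L\}$.

Since $q=0$, we have $f=|\nabla f|^2+R$. As $\nabla f=\frac r2\partial_r$, this bounds $f$ on $\partial\Omega$. Since $\Delta f=w>0$, we get $R\leq f\leq C$ on $\Omega$. The Hamilton--Ivey estimate \cite[Theorem 4.1]{Ha2} says that $R\geq\nu(\log(t\nu)-3)$ wherever the least eigenvalue $-\nu$ of the curvature operator is negative, in Hamilton's normalization. Hence $|\Rm|\leq C$. By self-similarity this is (R2), and Shi's estimates bound all derivatives of the curvature.

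\emph{Step 2: the curvature is negative deep inside $\Omega$.} The function $\psi=f+\frac32=w+|\nabla f|^2$ is positive and bounded on $\Omega$, and $\Delta_f\psi=\psi$. Suppose that $B(x,D)\subset\Omega$, and write $d=d(x,\cdot)$. By Laplacian comparison, $\cosh(cd)$ is a supersolution of this equation on the ball, for a small uniform $c$. So $\psi\leq C\cosh(cd)/\cosh(cD)$.

For large $D$, it follows that $|\nabla f|$ is small on $B(x,1)$. As $\nabla^3f=\nabla\Ric$ is bounded, $\nabla^2f$ is small at $x$. Then $\Ric$ is close to $-\frac12g$, and the sectional curvatures are close to $-\frac14$. We fix $D$ such that they are negative at all points of $\Omega$ at distance at least $D$ from $\partial\Omega$.

\emph{Step 3: a gradient bound.} Let $\varphi(\cdot,s)$ be the harmonic map heat flow from the unit round sphere into $(M,g(1))$, starting from the inclusion of $\partial\Omega$. It stays in $\Omega$, by convexity of $r^2$. Its energy and its total dissipation $\iint|\partial_s\varphi|^2$ are uniformly bounded. The density $e=|d\varphi|^2$ satisfies
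\begin{equation}\label{boch}
(\partial_s-\Delta)e\leq-2e+Ce^2,
\end{equation}
and the last term can be omitted where the target is negatively curved. A bound on $e$ gives bounds on all higher derivatives.

We claim that $e$ is uniformly bounded. Let $s_k$ be the first time at which $\sup e=4^k$, for $k$ large. By \eqref{boch}, $s_k-s_{k-1}\geq c\,4^{-k}$. Also by \eqref{boch}, a maximum point at time $s_k$ is mapped within distance $D$ of $\partial\Omega$.

If the claim fails, the pigeonhole principle gives a sequence of expanders and integers $k\to\infty$ for which the dissipation on $[s_{k-1},s_k]$ tends to zero. Based on $\partial\Omega$, the targets subconverge to a complete gradient expanding soliton. Rescale the domain by $2^k$ around the maximum point. The maps subconverge to a nonconstant harmonic map from $\mathbb C$, of finite energy, along which $f\leq C$. This contradicts Lemma \ref{harm}. So $e\leq C$, and the heat flow exists for all time.

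\emph{Step 4: the diameter bound.} We claim that for each $\eps>0$, we have $\sup e\leq\eps$ at some time $s\leq s(\eps,\Gamma)$. Otherwise the dissipation bound gives a sequence of time slices $\varphi_j$ with uniformly bounded derivatives, with $\sup e>\eps$, and with tension $\tau(\varphi_j)\to0$.

If their images stay within bounded distance of $\partial\Omega$, we obtain a nonconstant harmonic sphere in a limit soliton, contradicting Lemma \ref{harm}. If not, their images, which have bounded diameter, eventually lie in the negatively curved region. The integrated Bochner formula then gives $\int e\leq\int|\tau(\varphi_j)|^2\to0$. With the derivative bounds, this contradicts $\sup e>\eps$.

Take $\eps\leq1/C$ in \eqref{boch}. After the corresponding time, $e$ decays exponentially, and so does $|\partial_s\varphi|$ by interior estimates. Thus $\varphi$ is a null-homotopy of $\partial\Omega$ which moves each point by a bounded distance. For any interior point $x$ of $\Omega$, the class of $\partial\Omega$ in $H_2(M\setminus\{x\};\mathbb Z_2)$ is nonzero. So the homotopy covers $\Omega$. Hence $\Omega$ has bounded diameter, and (R3) follows by self-similarity.
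\end{proof}

\begin{lem}\label{open}
Let $g$ be an expander with link $\gamma$, and let $\gamma_j\to\gamma$ smoothly. For large $j$ there are expanders $g_j$ with link $\gamma_j$, which converge to $g$.
\end{lem}
\begin{proof}
Let $\cone_j$ be the cone over $\gamma_j$, and $\eps_j=\sup|\gamma_j-\gamma|$. For small $s$, solve \eqref{dt} with background $g$ and
\[h(s)=\chi(r/\sqrt s)(g_{\cone_j}-g_\cone).\]
By Proposition \ref{stab} and (D2), $|\nabla^kh|\leq C_k\eps_j(t-s)^{-k/2}$ for $t\in(s,1]$. So the Ricci flow $\Psi_t^*(g+h)$ has $|\Rm|\leq C/(t-s)$.

Up to time $t$, the maps $\Psi$ move points by at most $C\eps_j\sqrt t$ while they lie in $\{r\geq\sqrt t\}$. In particular $\Psi_t$ sends $\{r\leq\sqrt t\}$ into $\{r\leq2\sqrt t\}$, which gives (R3) uniformly. As $s\to0$, the initial metrics converge to $g_{\cone_j}$ smoothly on compact sets.

The proofs of Lemmas \ref{est} and \ref{comp} now give, as $s\to0$, a limit flow $g_j$ out of $\cone_j$, with constants independent of $j$. It is an expander by Theorem \ref{selfsim}. Moreover $g_j(1)$ is isometric to a metric which is $C_k\eps_j$-close to $g(1)$ in each $C^k$. The isometry moves the points of $\{r\geq2\}$ by at most $C\eps_j$.

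Any limit of the $g_j$ is therefore an expander whose time one slice is isometric to $g(1)$, by a map which is the identity on $\{r\geq2\}$. The two soliton fields differ by a Killing field which vanishes on this set, so they agree. The isometry thus commutes with their flows, and is an isomorphism.
\end{proof}

\begin{lem}\label{flat}
The only expander over the unit round sphere is the static flow on $\mathbb R^3$.
\end{lem}
\begin{proof}
Here $\Rm=0$ at $t=0$, and $|\partial_t\Rm|\leq Cr^{-4}$ by Lemma \ref{est}. So at $t=1$ we have $|\Rm|\leq Cr^{-4}$, and $R$ is integrable. Its negative part $R_-$ satisfies
\[\Delta_fR_-\geq-R_-+\tfrac23R_-^2\]
in the sense of distributions. Integrate against the unweighted volume, using cutoffs in $r$. This gives
\[\int R_-\big(1-w-\tfrac23R_-\big)\geq0.\]
Where $R_->0$ we have $R_-=\frac32-w$, so the integrand equals $-\frac13wR_-$. As $w>0$, we conclude that $R\geq0$.

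By Lemma \ref{est}, $g(1)$ is asymptotically flat of order $2$, so its mass is zero. The rigidity case of the positive mass theorem \cite{SY} shows that $(M,g(1))$ is Euclidean space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(\gamma_y)_{y\in[0,1]}$ be the segment joining the unit round metric to a given metric on $S^2$. Let $N(y)$ be the number of isomorphism classes of expanders with link $\gamma_y$. By Proposition \ref{proper}, all these expanders lie in one family $\mathcal F$. By Lemma \ref{comp} and Theorem \ref{selfsim}, every sequence of them subconverges to an expander.

Suppose that $y_j\to y$, and that two sequences of expanders with links $\gamma_{y_j}$ have isomorphic limits. Lemma \ref{comp} gives maps $\phi_j$ at time $1$, and self-similarity transports them to every time $s$. By Proposition \ref{crit}, the two expanders are isomorphic for large $j$.

Together with compactness, this shows that $N(y)$ is finite and that $\limsup N(y_j)\leq N(y)$. Lemma \ref{open} gives $\liminf N(y_j)\geq N(y)$. So $N$ is constant, and equals $1$ by Lemma \ref{flat}. In view of Theorem \ref{selfsim}, this proves the result for cones.

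Finally, let $X$ be closed, with spherical links, and consider two flows out of $X$. By Lemma \ref{comp}, there is a sequence $\lambda_j\to0$ along which both have tangent flows at every singular point. At each point these are flows out of the same cone over $S^2$, so they are isomorphic. Theorem \ref{tangent} shows that the two flows are isomorphic.
\end{proof}

\end{document}
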